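\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\SL{\mathrm{SL}(2,\mathbb{C})}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\T{\mathcal{T}}
\def\D{\mathcal{D}}
\def\V{\mathbb{V}}
\def\Vol{\mathrm{Vol}}
\def\ev{\mathrm{ev}}
\def\od{\mathrm{odd}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Log{\operatorname{Log}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Exact formulae for Reidemeister torsion]
{Exact formulae for Reidemeister torsion, complex volume, and Zograf infinite product}
\author{Claude}
\date{Autonomous unpublished manuscript}

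\thanks{2020 Mathematics Subject Classification 57Q10, 57K32, 58J28, 58J52.}

\begin{abstract}
We determine the Reidemeister torsion of every nontrivial symmetric power of the holonomy of a closed hyperbolic 3-manifold, including its phase and sign, in terms of complex volume and Zograf infinite product. We extend the formula to manifolds with cusps and deduce a conjecture of Aso on twisted Alexander invariants.
\end{abstract}

\maketitle

\section{Introduction}

The factorization formula of Zograf \cite{Z} and McIntyre--Takhtajan \cite{MT} expresses the determinant of a Laplacian on a Riemann surface through the Liouville action and an infinite product. Park \cite{P1} found an analogue for hyperbolic 3-manifolds. The purpose of this paper is to give the exact form of that analogue.

Let $\M=\Gamma\backslash\mathbb{H}^3$ be an oriented complete hyperbolic manifold of finite volume. We lift $\Gamma$ to $\SL$, which amounts to choosing a spin structure, and write $\rho_m$ for the $m$-th symmetric power of the lift. For loxodromic $\gamma$, let $q_\gamma^{1/2}$ be the eigenvalue of modulus less than one. The Zograf infinite products are
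\[
F_n=\prod_{[\gamma]_{\rm p}}\prod_{k\ge n}(1-q_\gamma^{k}),\qquad
G_n=\prod_{[\gamma]_{\rm p}}\prod_{k\ge n}(1-q_\gamma^{k+1/2}),
\]
where $[\gamma]_{\rm p}$ runs over the primitive loxodromic conjugacy classes. They converge absolutely for $n\ge3$ and $n\ge2$ respectively. The values $F_2$ and $G_1$ are defined by analytic continuation in \eqref{e:Phi}. For closed $\M$ and $n\ge3$, the main theorem of \cite{P1} reads
\begin{equation}\label{e:park}
\Big(\frac{\T_0(\M,\rho_{2n-2})}{\T(\M,\rho_{2n-2})}\Big)^{12}
=e^{6\pi i\theta_{2n-2}}\exp\Big(\frac2\pi(6n^2-6n+1)\V\Big)F_n^{12}.
\end{equation}
Here $\T$ is the Reidemeister torsion and $\V\in\C/i\pi^2\Z$ is the complex volume. The term $\T_0$ is the torsion of the generalized kernel of a non-selfadjoint Laplacian, and $\theta_{2n-2}$ is a combination of eta invariants. Neither of these two terms is evaluated there.

The absolute value of the torsion is well understood by the works of M\"uller \cite{Mu12} and Menal-Ferrer--Porti \cite{MFP}. Park \cite{P2} proved an equality of absolute values for manifolds with cusps and conjectured a complex version of it; see also \cite{P3}. (Our comparisons refer to the preprints \cite{P1,P2}.) The works \cite{Mu20,Sp} relate Ruelle zeta functions to the complex torsion of Cappell--Miller \cite{CM}, which sees only $\T^2$. Recently Aso \cite{A} conjectured, on numerical evidence, that for knots the phases of the torsions recover the Chern--Simons invariant.

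For closed $\M$, let $\eta(\M)$ be the eta invariant of the odd signature operator, $b_1$ the first Betti number, and $\mathrm{Rok}\in\Z/16$ the Rokhlin invariant of the spin structure. The complex volume has the canonical representative
\[
\V(\M)=\Vol(\M)+3\pi^2i\,\eta(\M)\in\C .
\]
The torsion $\T(\M,\rho_m)$ is a well-defined complex number for odd $m$. For even $m$ we fix its sign by Poincar\'e duality, as in Subsection \ref{ss:torsion}.

\begin{theorem}\label{t:main}
For every closed oriented hyperbolic $3$-manifold $\M$, the following equalities hold:
\begin{align}
\T(\M,\rho_{2n-2})^{-1}&=i^{\,1+b_1}\exp\Big(\frac1\pi\Big(n^2-n+\frac16\Big)\V(\M)\Big)F_n&&(n\ge2),\label{e:even}\\
\T(\M,\rho_{2n-1})^{-1}&=\exp\Big(\frac1\pi\Big(n^2-\frac1{12}\Big)\big(\V(\M)+3\pi^2i\,\mathrm{Rok}\big)\Big)G_n&&(n\ge1).\label{e:odd}
\end{align}
\end{theorem}

Thus $\T_0$, $\theta_{2n-2}$ and the twelfth power all disappear from \eqref{e:park}, and no root of unity is left undetermined. Every acyclic $\rho_m$ is covered, including the standard and the adjoint representations. Remark \ref{r:T0} explains what happens to $\T_0$.

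Now let $\M$ have $h$ cusps. Choose peripheral bases $(\mu_j,\lambda_j)$ whose cusp shapes $\tau_j$ satisfy $\Im\tau_j>0$. For even $m$, the curves $\mu_j$ determine a torsion $\T(\M,\rho_m;\mu)$. For odd $m$ we assume, as in \cite{MFP,P2}, that the spin structure is \emph{acyclic}, that is, each cusp has a peripheral element of trace $-2$. This is automatic for knots. Let $\eta_D$ be the Dedekind eta function.

\begin{theorem}\label{t:cusp}
{\rm(a)} There is a representative $\V\in\C$ of the complex volume of $\M$ such that, for all $n\ge2$,
\[
\T(\M,\rho_{2n-2};\mu)^{-1}=(-1)^{h(n-1)}\exp\Big(\frac1\pi\Big(n^2-n+\frac16\Big)\V\Big)F_n\prod_{j=1}^h\eta_D(\tau_j)^2 .
\]
{\rm(b)} For an acyclic spin structure, choose the bases so that $\tr\mu_j=-2$ and $\tr\lambda_j=2$. There is a representative $\V'\in\C$ of the complex volume such that, for all $n\ge1$,
\[
\T(\M,\rho_{2n-1})^{-1}=(-1)^{hn}\exp\Big(\frac1\pi\Big(n^2-\frac1{12}\Big)\V'\Big)G_n\prod_{j=1}^h\frac{\eta_D(\tau_j/2)^2}{\eta_D(\tau_j)^2}.
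\]
\end{theorem}

The representatives are obtained as limits along explicit Dehn fillings. The twelfth power of (a) does not depend on the representative. It is the equality conjectured in \cite{P2}, at the complete structure, and it shows that the unknown constant there is $1$. That conjecture is also stated for nearby incomplete structures, about which we make no claim.

\begin{corollary}\label{c:limit}
In each of the above cases, write $\T_m$ for the torsion of $\rho_m$ and $\ell_{\min}$ for the length of the shortest closed geodesic. As $m\to\infty$ with fixed parity,
\[
\frac{\T_m^2}{\T_{m-2}\T_{m+2}}=\exp\Big(\frac2\pi\V\Big)\big(1+O(e^{-m\ell_{\min}/2})\big).
\]
For a hyperbolic knot, the quotient $\Delta_{m-2}(t)\Delta_{m+2}(t)/\Delta_m(t)^2$ of the twisted Alexander invariants attached to the $\rho_m$ takes this same value at $t=1$. Hence Conjecture~1 of \cite{A} holds.
\end{corollary}

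The main new ingredient is Theorem \ref{t:sign}, a Cheeger--M\"uller theorem with sign. The square of the torsion is known analytically by Burghelea--Haller \cite{BH}, Su--Zhang \cite{SZ} and Cappell--Miller \cite{CM}. The refined analytic torsion of Braverman--Kappeler \cite{BK} gives the torsion itself up to a phase which is locally constant on the representation variety (see also \cite{Hu}). The holonomy cannot be joined to a unitary representation, so we join it to the trivial connection through non-flat connections. The use of non-flat connections to fix a sign goes back to Taubes \cite{Ta}, and the comparison of two Witten deformations to \cite{BFK}. The passage to cusps by Dehn filling and modularity follows \cite{MFP,P2}. To reach $F_2$ and $G_1$ we add a uniform estimate outside the domain of absolute convergence.

Section 2 fixes conventions. In Section 3 we treat the Selberg zeta functions and compute the constants in their functional equations. Section 4 contains the Cheeger--M\"uller theorem with sign, and Section 5 the proof of Theorem \ref{t:main}. Manifolds with cusps are treated in Section 6.

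\section{Basic Materials}

Unless stated otherwise, $\M$ is closed until Section 6. We put
\[
V_m=S^m(\C^2),\qquad r=m+1,\qquad J=\{-m,-m+2,\dots,m\},\qquad c_m=\tfrac12\sum_{j\in J}j^2=\frac{r^3-r}6 .
\]

\subsection{Principal series and trace formula}
Let $G=\SL$ and $K=\mathrm{SU}(2)$. We orient $\mathbb{H}^3=\{(z,t)\}$, $z=x+iy$, by $dx\wedge dy\wedge dt$. Put $n_z=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $a_w=\mathrm{diag}(e^{w/2},e^{-w/2})$, where $w=\ell+i\theta\in\C/4\pi i\Z$. A loxodromic $\gamma\in\Gamma$ is conjugate to $a_w$ with $w=\ell_\gamma+i\theta_\gamma$ and $\ell_\gamma>0$. We put $D(\gamma)=|e^{w/2}-e^{-w/2}|^2$ and write $\gamma_0$ for the primitive root of $\gamma$. The flat bundle of $\rho_m$ is $E_m=\Gamma\backslash G\times_KV_m$.

For $k\in\Z$ and $\nu\in\C$, let $\pi_{k,\nu}$ be the right regular representation on the functions with
\[
\varphi(n_za_wg)=e^{(1+\nu)\ell+ik\theta/2}\varphi(g).
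\]
Its $K$-types are $V_{|k|},V_{|k|+2},\dots$, each occurring once. The nontrivial irreducible unitary representations of $G$ are the $\pi_{k,\nu}\cong\pi_{-k,-\nu}$ with $\nu\in i\R$, or with $k=0$ and $\nu\in(-1,1)$. In the Grothendieck group, the trivial representation is $\pi_{0,1}-\pi_{2,0}$.

We can therefore write $L^2(\Gamma\backslash G)$ as a formal sum of representations $\pi_{k,\nu}$. Let each term contribute $\nu$ to a multiset $S_k$ and $-\nu$ to $S_{-k}$. Then $S_{-k}=-S_k$, and $S_k\subset i\R$ for $k\ne0$. Only $0\in S_{\pm2}$ can have negative multiplicity. For $\phi\in C_c^\infty(\R)$ and $\hat\phi(\nu)=\int\phi(u)e^{-\nu u}du$, the Selberg trace formula \cite{W,BO} is
\begin{equation}\label{e:trace}
\sum_{\nu\in S_k}\hat\phi(\nu)=\frac{\Vol}{\pi}\Big(\frac{k^2}4\phi(0)-\phi''(0)\Big)
+\sum_{[\gamma]\ne1}\frac{\ell_{\gamma_0}}{D(\gamma)}\Big(e^{ik\theta_\gamma/2}\phi(\ell_\gamma)+e^{-ik\theta_\gamma/2}\phi(-\ell_\gamma)\Big).
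\end{equation}

\subsection{Eta invariant and Chern--Simons invariant}
Let $\M$ be any closed connected oriented Riemannian 3-manifold and $d_A=d+A$ a connection on $\M\times\C^r$. Put $\delta_A=(-1)^p*d_A*$ on $p$-forms. Let $\star$ be $*$ in degrees $1,2$ and $-*$ in degrees $0,3$. The odd signature operator is
\[
B=B_A=\star(d_A+\delta_A):\Omega^{\ev}\to\Omega^{\ev}.
\]
For flat $A$ we put $\Delta=(d_A+\delta_A)^2$ and write $\Delta_p$ for its restriction to $p$-forms. Then $B^2=\Delta$ on even forms. Define
\begin{equation}\label{e:xi}
\mathrm{cs}(A)=\int_{[0,1]\times\M}\mathrm{ch}_2(d+zA),\qquad \xi(A)=\frac r2\big(\eta(\M)+1+b_1\big)+2\,\mathrm{cs}(A),
\end{equation}
where $z$ is the coordinate on $[0,1]$. For unitary $A$, the variation formula of \cite{APS} gives
\begin{equation}\label{e:APS}
\tfrac12\big(\eta(B_A)+\dim\ker B_A\big)\equiv\xi(A)\pmod\Z .
\end{equation}

Now let $\M$ be hyperbolic. Choose a compact spin 4-manifold $W$ with $\partial W=\M$, with a metric which is a product near the boundary. Let $\sigma$ be its signature, $\chi$ its Euler characteristic, and $p=\int_Wp_1$ the integral of its Pontryagin form. By \cite{APS} and Poincar\'e duality,
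\begin{equation}\label{e:W}
p=3(\eta(\M)+\sigma),\qquad \chi\equiv1+b_1-\sigma\pmod2 .
\end{equation}
Moreover $\sigma\equiv\mathrm{Rok}$ modulo $16$. Put $\mathbb{U}=\Vol+i\pi^2p=\V(\M)+3\pi^2i\sigma$. A trivialization of the $\SL$-bundle $E_1$ writes the flat connection of $E_m$ as $d+A_m$.

\begin{lemma}\label{l:cs}
We have $\mathrm{cs}(A_m)\equiv c_m\big(\frac{\mathbb{U}}{4\pi^2i}+\frac\chi2\big)$ modulo $\Z$.
\end{lemma}

\begin{proof}
Since $\mathrm{cs}(A_m)=c_m\,\mathrm{cs}(A_1)$, we may take $m=1$. The bundle $E_1$ is the spinor bundle. Its Levi-Civita connection $\nabla$ extends to the half spinor bundle of $W$, whose $\mathrm{ch}_2$ has integral $p/4+\chi/2$.

The flat connection is $\nabla+\omega$, where $\omega=\frac12\left(\begin{smallmatrix}dt&dz\\d\bar z&-dt\end{smallmatrix}\right)$ at the point $(0,1)$. The curvature of $\nabla+s\omega$ is $(s^2-1)\omega^2$, and $\tr\omega^3=-\frac{3i}2\,d\mathrm{vol}$. Hence the transgression of $\mathrm{ch}_2$ from $\nabla$ to $\nabla+\omega$ is $\frac1{6\pi^2}\int_\M\tr\omega^3=\Vol/(4\pi^2i)$.
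\end{proof}

\subsection{Regularized determinants}
Let $P$ be an invertible elliptic operator whose principal symbol has no negative eigenvalue. We put $\det P=\exp(-\zeta_P'(0))$, with a spectral cut close to the negative axis. This does not depend on the cut, and it depends holomorphically on $P$. By a \emph{finite perturbation} we mean the addition of a finite rank operator with smooth kernel. For an invertible finite perturbation $P'$ of $P$,
\begin{equation}\label{e:fred}
\det P'=\det P\cdot{\det}_F(P^{-1}P'),
\end{equation}
where $\det_F$ is the Fredholm determinant (see \cite{KV}).

\begin{lemma}\label{l:eta}
For any connection $A$ and any invertible finite perturbation $P$ of $B_A$,
\[
\det(iP)^2=e^{2\pi i\xi(A)}\det(P^2),\qquad \det(iP)=e^{2\pi i\xi(A)}\det(-iP).
\]
\end{lemma}

\begin{proof}
By \eqref{e:fred}, the ratios of the two sides depend only on $A$, and they are holomorphic in $A$. So it suffices to treat unitary $A$. Let $P$ be the sum of $B_A$ and the projection onto its kernel. Then
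\[
\zeta_{\pm iP}(w)=\cos(\pi w/2)\zeta_{|P|}(w)\mp i\sin(\pi w/2)\eta(P,w).
\]
Hence $\det(\pm iP)=e^{\pm\pi i\eta(P)/2}\det|P|$, and \eqref{e:APS} applies.
\end{proof}

\subsection{Reidemeister torsion}\label{ss:torsion}
Let $X$ be a finite cell complex of Euler characteristic zero. A \emph{pairing} is a choice of orientations of the cells together with a bijection between the even and the odd cells. For an acyclic unimodular representation $\rho$ of dimension $r$, it allows us to define
\[
\T(X,\rho)=\det\big(d+\kappa:C^{\ev}(X,\rho)\to C^{\od}(X,\rho)\big),
\]
where $\kappa$ is any chain contraction. Up to sign this is the torsion used in \cite{P1,P2}. It is multiplicative in short exact sequences with compatible pairings. For self-dual $\rho$, such as $\rho_m$, it also equals $\det(\partial+\kappa:C_{\od}\to C_{\ev})$. A change of pairing multiplies it by $\varepsilon^r$, where $\varepsilon=\pm1$ is independent of $\rho$.

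For a closed oriented 3-manifold, let $\star_H:H^{\ev}(\M,\R)\to H^{\od}(\M,\R)$ be induced by $\star$ on harmonic forms. Give the real cellular cochains an inner product. We call a pairing \emph{positive} if
\[
\det(d+d^*+\star_H:C^{\ev}\to C^{\od})>0 .
\]
This condition is independent of the metric and of the inner product. We always use a positive pairing. The result is Turaev's sign-refined torsion \cite{Tu} for a homology orientation given by duality, so it is independent of the cell structure.

If $\M$ has cusps, let $X$ be its compact core, with boundary tori $T_j$, and fix any pairing. For odd $m$ and an acyclic spin structure, $\rho_m$ is acyclic \cite{MFP}. For even $m\ge2$, let $v_j\in V_m$ be a nonzero vector fixed by $\pi_1(T_j)$. By \cite{MFP}, $H_0(X,\rho_m)=0$, and the classes $v_j\otimes\mu_j$ and $v_j\otimes T_j$ are bases of $H_1$ and $H_2$. Adjoin to the chain complex generators $e_j^2,e_j^3$, paired with each other, with
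\begin{equation}\label{e:cone}
\partial e^2_j=v_j\otimes\mu_j,\qquad\partial e_j^3=v_j\otimes T_j .
\end{equation}
We define $\T(\M,\rho_m;\mu)$ as the torsion of this acyclic complex. Up to sign it is the torsion of \cite{MFP,P2}.

\section{Zeta functions}

For $\Re s>2$, the Selberg zeta function is
\[
Z(\sigma_k,s)=\prod_{[\gamma]_{\rm p}}\prod_{a,b\ge0}\big(1-e^{ik\theta_\gamma/2}q_\gamma^a\bar q_\gamma^{\,b}e^{-s\ell_\gamma}\big).
\]
As in \cite{P1}, cancellation of factors gives
\begin{equation}\label{e:Phi}
\Phi_m(s):=\prod_{[\gamma]_{\rm p}}\prod_{a\ge0}\big(1-q_\gamma^{1+m/2+a}e^{-s\ell_\gamma}\big)=\frac{Z(\sigma_{-m-2},s+1+m/2)}{Z(\sigma_{-m},s+2+m/2)} .
\end{equation}
We put $\Phi_m=\Phi_m(0)$, so that $F_n=\Phi_{2n-2}$ and $G_n=\Phi_{2n-1}$. For $m\ge1$ this value is finite and nonzero, by the next proposition for closed $\M$ and by Lemma \ref{l:unif} for cusped $\M$.

For a multiset $S$ in a vertical strip, let $\widehat\prod_{S}(s)$ be the zeta regularized product of the numbers $s+\nu$, $\nu\in S$, formed with the principal branch. Finitely many factors can be taken out of such a product. The following is a form of the well-known determinant formula.

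\begin{proposition}\label{p:Z}
We have $Z(\sigma_k,1+s)=\widehat\prod_{S_k}(s)$.
\end{proposition}

\begin{proof}
Let $\Re s>1$ and $\Re w\gg0$. By approximation, \eqref{e:trace} applies to $\phi(u)=u_+^{w-1}e^{-su}/\Gamma(w)$. The volume term vanishes, so
\[
\sum_{\nu\in S_k}(s+\nu)^{-w}=\frac1{\Gamma(w)}\sum_{[\gamma]\ne1}\frac{\ell_{\gamma_0}}{D(\gamma)}e^{ik\theta_\gamma/2}\ell_\gamma^{w-1}e^{-s\ell_\gamma}.
\]
The right hand side is entire in $w$, and its derivative at $w=0$ is $-\log Z(\sigma_k,1+s)$. The equality extends to all $s$ by analytic continuation.
\end{proof}

We quote two known equalities. The first is the functional equation \cite[Theorem 3.18]{BO}, which holds with some constant $\epsilon_k$. The second is the determinant formula for $\Delta_0$ on $E_m$ \cite[Subsection 4.1]{P1}:
\begin{align}
Z(\sigma_k,1+s)&=\epsilon_k\exp\Big(\frac{\Vol}\pi\Big(\frac{s^3}3-\frac{k^2s}4\Big)\Big)Z(\sigma_{-k},1-s),\label{e:FE}\\
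\det(\Delta_0-1+s^2)&=\exp\Big(-\frac{r\Vol}{6\pi}s^3\Big)\prod_{j\in J}Z(\sigma_j,1+s-j/2).\label{e:det0}
\end{align}
Clearly $\epsilon_k\epsilon_{-k}=1$. Also $\epsilon_0=1$, since $0$ has even multiplicity in $S_0$.

The decomposition of $L^2(\Gamma\backslash G)$ splits $\Omega^*(\M,E_m)$ into finite dimensional complexes $C(\pi)=(\pi\otimes\Lambda^*\mathfrak p^*\otimes V_m)^K$, each preserved by $\star$. Here $\mathfrak p$ is the tangent space of $G/K$ at the origin.

\begin{lemma}\label{l:spec}
Put $x=\nu-k/2$. The eigenvalues of $iB$ on $C^{\ev}(\pi_{k,\nu})$ are
\[
1+x\ \text{ if }k-2\in J,\qquad 1-x\ \text{ if }k+2\in J,\qquad \pm i\sqrt{1-x^2}\ \text{ if }k\in J .
\]
If $k\in J$, then $C^0(\pi_{k,\nu})$ is a line on which $\Delta_0=1-x^2$. Otherwise it is zero.
\end{lemma}

\begin{proof}
The complex $C(\pi_{k,\nu})$ consists of the $V_m$-valued forms $\alpha$ on $\mathbb{H}^3$ with
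\[
(n_za_w)^*\alpha=e^{(1+\nu)\ell+ik\theta/2}\rho_m(n_za_w)\alpha .
\]
Let $v_j$ be a vector of weight $j\in J$. The complex is spanned by the forms $\rho_m(n_z)v_j\otimes\omega$, where $\omega$ is a scalar form that satisfies the same condition with $m=0$ and with $(k,\nu)$ replaced by $(k+j,\nu')$, $\nu'=\nu+j/2$. Differentiating $\rho_m(n_z)v_j$ raises the weight. So $B$ and $\Delta_0$ are block triangular, and the diagonal blocks are the untwisted operators acting on $\omega$.

A nonzero $\omega$ exists only for $k+j=0,\pm2$. For $k+j=2$ and $k+j=-2$, the even forms are $*(t^{\nu'}dz)$ and $*(t^{\nu'}d\bar z)$ respectively, and
\[
i*d(t^{\nu'}dz)=\nu't^{\nu'}dz,\qquad i*d(t^{\nu'}d\bar z)=-\nu't^{\nu'}d\bar z .
\]
For $k+j=0$, the operator $B$ interchanges the lines spanned by $t^{1+\nu'}$ and $*(t^{\nu'}dt)$, and $B^2=1-\nu'^2$.
\end{proof}

The substitution $(k,\nu)\mapsto(-k,-\nu)$ interchanges the first two eigenvalues. Hence, as multisets,
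\begin{equation}\label{e:specB}
\mathrm{spec}(iB)=S\sqcup\{\pm i\sqrt\lambda:\lambda\in\mathrm{spec}\,\Delta_0\},\qquad S=\bigsqcup_{j\in J}(S_{j+2}-j/2).
\end{equation}
Up to finitely many terms, the zeta function of the second part is $2\cos(\pi w/2)\zeta_{\Delta_0}(w/2)$. So the regularized product of its nonzero elements is the determinant of $\Delta_0$ with the zero eigenvalues removed. By Proposition \ref{p:Z} and \eqref{e:det0}, a telescoping product gives
\begin{equation}\label{e:calZ}
\mathcal Z(s):=\frac{\widehat\prod_S(s)}{\det(\Delta_0+s^2+2s)}=\exp\Big(\frac{r\Vol}{6\pi}(1+s)^3\Big)\frac{Z(\sigma_{m+2},1+s-m/2)}{Z(\sigma_{-m},2+s+m/2)} .
\end{equation}

\begin{proposition}\label{p:eps}
For $k\ge0$,
\[
\epsilon_k=\exp2\pi i\Big(\frac{k^3-2k}{24}\,p+\frac{k^3-k}{12}\,\chi\Big).
\]
\end{proposition}

\begin{proof}
The case $k=0$ is known. For $k=1$, let $\mathsf D$ be the Dirac operator of $\M$, regarded as the boundary operator of the Dirac operator of $W$. On the horospherical spinors of weight $\pm1$, the operator $i\mathsf D$ acts by $\pm\nu$. The sign is the one found above for weight $\pm2$, because $B$ has the symbol of $\mathsf D$ twisted by the spinor bundle. So $\mathrm{spec}(i\mathsf D)=S_1$. Letting $s\to0$ in \eqref{e:FE}, we get from Proposition \ref{p:Z} and the index theorem of \cite{APS} that
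\[
\epsilon_1=\exp\pi i\big(\eta(\mathsf D)+\dim\ker\mathsf D\big)=\exp(-2\pi ip/24).
\]

For $m\ge0$, apply the second equality of Lemma \ref{l:eta} to the sum of $B$ and the spectral projection onto its generalized kernel. The symmetric part of \eqref{e:specB} contributes $1$. Each zero in $S$ contributes $i/(-i)=s/(-s)$. Hence
\[
e^{2\pi i\xi(A_m)}=\lim_{s\to0}\prod_{j\in J}\frac{Z(\sigma_{j+2},1+s-j/2)}{Z(\sigma_{-j-2},1-s+j/2)}=\epsilon_{r+1}\epsilon_{r-1}\,e^{c_m\Vol/\pi}.
\]
By \eqref{e:xi}, \eqref{e:W} and Lemma \ref{l:cs}, this says that
\[
\epsilon_{r+1}\epsilon_{r-1}=\exp2\pi i\Big(\frac{r^3+r}{12}\,p+\frac{r^3+2r}6\,\chi\Big).
\]
The asserted values satisfy this recursion.
\end{proof}

\section{Determinant and Torsion}

In this section $\M$ is any closed connected oriented Riemannian 3-manifold. Let $F$ be the $m$-th symmetric power of a flat $\SL$-bundle, and assume that $F$ is acyclic. A trivialization of the $\SL$-bundle writes the connection of $F$ as $d+A$. The number $e^{\pi i\xi(A)}$ does not depend on the trivialization.

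For a finite dimensional acyclic complex $C$ on which $\star$ acts, put
\[
\mathsf t(C)=\det\big(-i\star(d+\kappa)|_{C^{\ev}}\big).
\]
If $\Delta$ is invertible on $C$, we can take $\kappa=\delta\Delta^{-1}$. Then $d+\kappa$ differs from $d+\delta$ by the factor $\Delta^{-1}$ on exact 2-forms, so that
\begin{equation}\label{e:finite}
\det\big((d+\delta)^{-1}(d+\kappa)|_{C^{\ev}}\big)=\frac{\det\Delta_0}{\det\Delta_1},\qquad \mathsf t(C)^{-1}=\frac{\det(iB)}{(\det\Delta_0)^2}.
\end{equation}
The first equality does not use $\star$.

Write $\Omega^*(\M,F)=\Omega'\oplus\Omega''$, where $\Omega'$ is a finite sum of generalized eigenspaces of $\Delta$ that contains the generalized kernel, and $\Omega''$ is the spectral complement. Double primes denote restriction to $\Omega''$.

\begin{theorem}\label{t:sign}
The following equality holds:
\[
\T(\M,F)^{-1}=e^{-\pi i\xi(A)}\,\mathsf t(\Omega')^{-1}\,\frac{\det(iB'')}{(\det\Delta_0'')^2}.
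\]
\end{theorem}

\begin{proof}
Fix a self-indexing Morse function $f_0$, and choose the trivialization so that $A=0$ near its critical points. The connections $d+zA$ preserve the invariant bilinear form $b$ of $V_m$, which is symmetric or skew. We write $Q^t$ for the transpose with respect to $\beta(\alpha,\alpha')=\int b(\alpha\wedge*\alpha')$.

\smallskip\noindent\emph{Step 1: a square root of the determinant.}
For a metric $g$, a real function $f$ and $z\in[0,1]$, put
\[
d_{f,z}=d+zA+df\wedge,\qquad \D_{f,z}=d_{f,z}+d_{f,z}^t .
\]
The restriction $\D^+_{f,z}:\Omega^{\ev}\to\Omega^{\od}$ is elliptic of index zero. Consider the functions $\Psi$, defined on its invertible finite perturbations, such that
\begin{equation}\label{e:Psi}
\Psi(Q)^2=\det(Q^tQ),\qquad\Psi(Q')=\Psi(Q)\,{\det}_F(Q^{-1}Q').
\end{equation}
By \eqref{e:fred} there are exactly two of them. They form a double cover of the space of triples $(g,f,z)$, with local sections given by continuous square roots of $\det(Q^tQ)$ for a fixed perturbation. The space of triples is convex, so the cover is trivial.

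For $z=0$, identify $\ker\D_{f,0}$ with the cohomology by $\alpha\mapsto[e^f\alpha]$, and let $\hat Q_f$ be $\D^+_{f,0}$ plus $\star_H$ on the kernel. This is a real operator tensored with the identity of $\C^r$, so $\hat Q_f^t\hat Q_f$ is positive. Thus $\Psi(\hat Q_f)$ is real, nonzero and continuous in $(g,f)$. We select the section $\Psi$ for which it is always positive.

For $f=0$, the ratio $\det(i\star Q)/\Psi(Q)$ does not depend on the perturbation, and it is continuous in $z$. Choosing $\star Q$ symmetric, we see from Lemma \ref{l:eta} that its square is $e^{2\pi i\xi(zA)}$. At $z=0$ it equals $e^{\pi i\xi(0)}$, by the computation in the proof of that lemma. Hence
\begin{equation}\label{e:Psi0}
\Psi(Q)=e^{-\pi i\xi(A)}\det(i\star Q)\qquad(f=0,\ z=1).
\end{equation}

\smallskip\noindent\emph{Step 2: reduction to a fourth root of unity.}
Let $z=1$, and split the complex $(\Omega^*,d_{f,1})$ as $\Omega'\oplus\Omega''$ by means of $\Delta=\D_{f,1}^2$. Put
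\[
\T_{\rm an}(g,f)=\Psi\big((d_{f,1}+\kappa)|_{\Omega'}\oplus\D^+_{f,1}|_{\Omega''}\big)\,\frac{\det\Delta''_0}{\det\Delta_1''}.
\]
By \eqref{e:finite} this is independent of the splitting, so it is continuous in $(g,f)$. For $f=0$, Lemma \ref{l:eta} gives
\[
\det\Delta_0''\det\Delta_1''=(-1)^{\dim\Omega'^{\ev}}e^{-2\pi i\xi(A)}\det(iB'')^2 .
\]
Together with \eqref{e:Psi0}, this shows that $\T_{\rm an}(g,0)^{-1}$ is the right hand side of the theorem.

If $b$ is symmetric, $\T_{\rm an}(g,f)^2$ is the Burghelea--Haller torsion of the form $e^{-2f}b$, with the convention of Subsection \ref{ss:torsion}. By \cite[Theorems 2.9 and 3.1]{SZ}, in odd dimension this torsion is independent of $g$ and $f$, and for a parallel form it equals the square of the combinatorial torsion. If $b$ is skew, we apply this to $F\oplus F$, which has a parallel symmetric form. In both cases $\T_{\rm an}/\T$ is a fourth root of unity, independent of $(g,f)$. It remains to show that its argument tends to $0$ for $f=Tf_0$ as $T\to\infty$.

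\smallskip\noindent\emph{Step 3: the small eigenvalues.}
Choose $g$ Euclidean in Morse charts and satisfying the Smale condition. The unstable manifolds form a cell decomposition \cite[Appendix]{BZ}. Let $C^*$ be the sum of one copy of $\C^r$ for each critical point. The normalized cut-off Gaussian forms define an embedding $\iota:C^*\to\Omega^*$, which preserves the Hermitian and the bilinear forms. Write $\D_z=\D_{Tf_0,z}$. Below, $c$ and $C$ denote positive constants independent of $T$ and $z$.

We use the following facts about the selfadjoint operator $\D_0$ \cite[Chapters 5 and 6]{Zh}. It has $\dim C^*$ eigenvalues of size $O(e^{-cT})$, and all others have modulus at least $2c\sqrt T$. Moreover $\D_0\iota=O(e^{-cT})$ in every $C^k$-norm.

Now $\D_z=\D_0+za$, where $a$ is a bundle map independent of $T$ with $a\iota=0$. So the spectrum of $\D_z$ lies within a bounded distance of that of $\D_0$, and the resolvent is $O(T^{-1/2})$ on the circle $|\lambda|=c\sqrt T$. Let $\Pi_z$ be the spectral projection for the interior of this circle. It has rank $\dim C^*$ and preserves parity. Its image $\Omega'$ and its kernel $\Omega''$ are $\beta$-orthogonal. Put $\iota_z=\Pi_z\iota$. Then
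\[
\iota_z-\iota=\frac1{2\pi i}\oint\lambda^{-1}(\lambda-\D_z)^{-1}\D_0\iota\,d\lambda=O(e^{-cT}).
\]
This holds in $L^2$, and also in $C^0$, because elliptic estimates lose only powers of $T$. The eigenvalues of $\D_z$ on $\Omega'$ are bounded. Those on $\Omega''$ have bounded imaginary part and modulus at least $c\sqrt T$.

For $z=0,1$, integration of $e^{Tf_0}\alpha$ over the unstable cells is a chain map $I$ to the cellular complex, which induces the de Rham isomorphism \cite[Appendix]{BZ}. On a $p$-cell we have $f_0\le p$. So in degree $p$,
\begin{equation}\label{e:I}
I\iota_z=u_p(T)\big(1+O(e^{-cT})\big)
\end{equation}
for a scalar $u_p(T)>0$. In particular $I:\Omega'\to C^*$ is an isomorphism of complexes.

\smallskip\noindent\emph{Step 4: the sign of the square root.}
Let $k:C^{\ev}\to C^{\od}$ be given by a positive pairing, and put
\[
Q_z=\iota_zk\iota_z^{-1}\oplus\D_z^+|_{\Omega''}.
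\]
The spectrum of $\D_z^2$ on $\Omega''^{\ev}$ lies in the right half plane. Let $L(z)=-\zeta'(0)$ be its logarithmic determinant, formed with the principal branch. It is continuous in $z$, and $L(0)$ is real. Since $k$ preserves the bilinear form and $\iota_z$ does so up to $o(1)$, \eqref{e:Psi} gives
\[
\Psi(Q_z)=\pm(1+o(1))\,e^{L(z)/2}
\]
uniformly in $z$, with a sign independent of $z$.

For $z=0$, transport the operators on $\Omega'$ to $C^*$ by $I$. By \eqref{e:I}, $\det_F(Q_0^{-1}\hat Q_{Tf_0})$ has the sign of $\det\big(k^{-1}(d+d^*+\star_H)\big)^r$, formed on the real cellular complex with some inner product. This is positive by the choice of $k$. Since $\Psi(\hat Q_{Tf_0})>0$, the sign above is $+$.

For $z=1$, the same transport shows that $\det\big((\iota_1k\iota_1^{-1})^{-1}(d_{f,1}+\kappa)\big)$ is $\T(1+o(1))$ times a positive number. Thus
\begin{equation}\label{e:arg}
\arg\frac{\T_{\rm an}}{\T}=\Im\Big(\tfrac32\Log\det\Delta_0''+\tfrac12\Log\det\Delta_2''-\Log\det\Delta_1''\Big)+o(1),
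\end{equation}
where $\Log\det=-\zeta'(0)$ is formed with the principal branch.

\smallskip\noindent\emph{Step 5: the large eigenvalues.}
Let $\vartheta(t)$ be the trace of $e^{-t\Delta_p''}$ for $z=1$ minus the same trace for $z=0$. Put $t_0=T^{-2/3}$.

First let $t\le t_0$. On the universal cover, both Laplacians become the untwisted Witten Laplacian tensored with the identity. That operator has the form $\nabla^*\nabla$ plus a potential bounded below by $-CT$. By semigroup domination, its heat kernel satisfies
\[
|k_T(t;x,y)|\le Ce^{CTt}t^{-3/2}e^{-d(x,y)^2/5t}.
\]
If $\rho$ is the holonomy of $F$, the two full heat traces differ by
\[
\sum_{\gamma\ne1}(\tr\rho(\gamma)-r)\int\tr k_T(t;x,\gamma x)\,dx,
\]
where the integral is over a fundamental domain. Both $\tr\rho(\gamma)$ and the number of orbit points grow at most exponentially in $d(x,\gamma x)$. Since $Tt\le t^{-1/2}$, the sum is $O(e^{-c/t})$. The two spaces $\Omega'^p$ have equal dimension and bounded eigenvalues, so their traces differ by $O(t)$. Hence $\vartheta(t)=O(t)$, uniformly in $T$.

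Now let $t\ge t_0$. For large fixed $C$, the Schatten $4$-norm of $(\D_z-iC)^{-1}$ is $O(T)$. By Weyl's inequality, the eigenvalues of $\D_z$ on $\Omega''$ satisfy $\sum|\lambda|^{-4}=O(T^4)$. They also satisfy $\Re\lambda^2\ge|\lambda|^2/2\ge cT$. Hence $|\vartheta(t)|\le CT^4t^{-2}e^{-cTt}$.

It follows that the difference of the two values of $\Log\det\Delta_p''$, which is $-\int_0^\infty\vartheta(t)\,dt/t$, tends to $0$. The value for $z=0$ is real. So the right hand side of \eqref{e:arg} tends to $0$, and $\T_{\rm an}=\T$.
\end{proof}

\section{Proof of Main theorem}

Let $\M$ be closed and hyperbolic, and let $m\ge1$. Then $E_m$ is acyclic \cite[Theorem VII.6.7]{BW}. For a finite dimensional acyclic complex $C$ with $\star$, put
\[
\mathcal Z_C(s)=\frac{\det(s+iB)}{\det(\Delta_0+s^2)\det(\Delta_0+s^2+2s)} .
\]
We claim that for every $\pi$ occurring in $L^2(\Gamma\backslash G)$, the complex $C=C(\pi)$ satisfies
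\begin{equation}\label{e:claim}
\lim_{s\to0}\mathcal Z_C(s)=\mathsf t(C)^{-1}.
\end{equation}
If $\Delta$ is invertible on $C$, this is \eqref{e:finite}. That covers the trivial representation, for which $C^0=C^3=0$ and $d:C^1\to C^2$ is bijective.

Let $\pi=\pi_{k,\nu}$ with $k\ge0$. The complex is zero unless $k\equiv m$ modulo $2$ and $k\le m+2$. In the remaining cases, Lemma \ref{l:spec} gives
\[
\mathcal Z_C(s)=1\quad(k\le m-2),\qquad \frac1{s+1+m/2-\nu}\quad(k=m),\qquad s+\nu-\frac m2\quad(k=m+2).
\]
At a unitary parameter $\nu$, each expression is jointly continuous in $(\nu,s)$ near $s=0$. For nearby $\nu$ the complex stays acyclic and $\mathsf t(C)$ is continuous. For generic nearby $\nu$, the operator $\Delta$ is invertible. This proves \eqref{e:claim}.

Both sides of \eqref{e:claim} are multiplicative, and it holds wherever $\Delta$ is invertible. So it holds for the generalized kernel of $\Delta$ in each $C(\pi)$, and hence for the whole generalized kernel $\Omega'$. By \eqref{e:specB}, \eqref{e:calZ} and Theorem \ref{t:sign},
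\[
\mathcal Z(0)=\mathsf t(\Omega')^{-1}\frac{\det(iB'')}{(\det\Delta_0'')^2}=e^{\pi i\xi(A_m)}\,\T(\M,\rho_m)^{-1}.
\]
On the other hand, we apply \eqref{e:FE} to the numerator of \eqref{e:calZ} and use \eqref{e:Phi}. This gives
\[
\mathcal Z(0)=\epsilon_{r+1}\exp\Big(\frac{r^3+3r^2-r-1}{12\pi}\Vol\Big)\Phi_m .
\]
By \eqref{e:xi}, \eqref{e:W} and Lemma \ref{l:cs},
\[
e^{-\pi i\xi(A_m)}=\exp\Big(-\frac{c_m}{2\pi}\mathbb{U}-\pi ic_m\chi-\frac{\pi ir}2\Big(\frac p3+1+b_1-\sigma\Big)\Big).
\]
Inserting the value of $\epsilon_{r+1}$ from Proposition \ref{p:eps}, we obtain
\[
\T(\M,\rho_m)^{-1}=i^{\,r(r+1)\chi-r(1+b_1-\sigma)}\exp\Big(\frac{3r^2-1}{12\pi}\mathbb{U}\Big)\Phi_m .
\]
Since $r(r+1)$ is even, \eqref{e:W} shows that the power of $i$ equals $i^{\,r^2(1+b_1-\sigma)}$.

If $r=2n$, this power is $1$, and we have \eqref{e:odd}. If $r=2n-1$, it is $i^{\,1+b_1-\sigma}$. In that case replacing $\mathbb{U}$ by $\V(\M)+3\pi^2i\sigma$ produces the factor $i^{\,\sigma(6n^2-6n+1)}=i^\sigma$, and we have \eqref{e:even}. This completes the proof of Theorem \ref{t:main}. \qed

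\begin{remark}\label{r:T0}
By Lemma \ref{l:spec}, $\Delta$ has a kernel only for even $m$ and only in $C(\pi_{2,0})$, which occurs $b_1$ times. With the normalization of \cite{CM}, each copy contributes
\[
\lim_{\nu\to0}\frac{(\nu(2-\nu))^2}{-\nu^2}=-4
\]
to $\T_0^2$. The limit $s\to0$ in \cite[Section 5]{P1} treats $(s^2-2s)(s^2+2s)s^2$ as $s^4$ rather than $-4s^4$, and the omitted factor cancels $\T_0^2$. So when $b_1>0$, the term $\T_0$ has to be deleted from \eqref{e:park}.
\end{remark}

\section{Hyperbolic manifolds with cusps}

\subsection{Dehn filling}
Let $\M$ have $h$ cusps. For $N\in12\mathbb{N}$, let $\M_N$ be the Dehn filling along the curves $\alpha_j=\mu_j+N\lambda_j$. We recall the following facts \cite{NZ,Y,MFP}. For large $N$ the manifold $\M_N$ is hyperbolic, and its holonomy, restricted to $\Gamma$, tends to that of $\M$. The logarithmic holonomies of $\mu_j$ and $\lambda_j$ are $u_j$ and $\tau_{j,N}u_j$, where $\tau_{j,N}\to\tau_j$ and $u_j(1+N\tau_{j,N})=2\pi i$. The $j$-th core geodesic is homotopic to $\lambda_j$, so its multiplier is
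\[
q_j=e^{2\pi i\tau_j'},\qquad\tau_j'=\frac{\tau_{j,N}}{1+N\tau_{j,N}}\longrightarrow0 .
\]
Its complex length $-2\pi i\tau_j'$ tends to $0$. So by Yoshida's theorem, $\V(\M_N)$ tends to the complex volume of $\M$ in $\C/i\pi^2\Z$.

In case (b), $\alpha_j$ is mapped to the identity of $\SL$. Hence the spin structure extends to $\M_N$, and $q_j^{1/2}=e^{\pi i\tau_j'}$. In case (a) only even weights occur, and we give $\M_N$ any spin structure.

The $\M_N$ converge geometrically to $\M$. For a small fixed Margulis constant, the thin part of $\M_N$ consists of tubes around the cores, whose radii tend to infinity. The thick part has bounded diameter. The boundary tori are flat, with bounded diameter and with injectivity radius bounded below. Apart from powers of the cores, the closed geodesics of bounded length converge, with their holonomies, to those of $\M$, and the number of those of length at most $t$ is $O(e^{2t})$ uniformly in $N$ \cite[Section 6]{MFP}.

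Let $Z_N^\circ$ and $\Phi^\circ_{m,N}$ be the products for $\M_N$ with the cores omitted. By the last statement, $Z_N^\circ(\sigma_k,s)\to Z(\sigma_k,s)$ for $\Re s>2$.

\begin{lemma}\label{l:unif}
Let $k\ge3$, with $k$ even in case {\rm(a)}. Then $Z^\circ_N(\sigma_{-k},s)$ and $Z(\sigma_{-k},s)$ extend holomorphically and without zeros to $\Re s>1$, and the convergence holds there. In particular $\Phi^\circ_{m,N}\to\Phi_m$ for all $m\geq1$ of the relevant parity.
\end{lemma}

\begin{proof}
Let $\Theta_N(\phi)$ be the sum over conjugacy classes in \eqref{e:trace} for $\M_N$, with the powers of the cores omitted. We show that there are $C$ and $l$, independent of $N$, such that
\begin{equation}\label{e:temp}
|\Theta_N(\phi)|\le CR^{4}\|\phi\|_{C^l}\qquad\text{if }\ \operatorname{supp}\phi\subset[-R,R],\ R\ge1 .
\end{equation}
This is sufficient. Indeed, the lengths occurring in $\Theta_N$ are bounded below, and $-\log Z_N^\circ(\sigma_{-k},1+s)$ is obtained by applying $\Theta_N$ to $e^{-s|u|}/|u|$ on the negative axis. Cutting this function by a partition of unity into pieces of bounded width, we see from \eqref{e:temp} that the logarithms are holomorphic and locally uniformly bounded for $\Re s>0$. The theorems of Vitali and Hurwitz then give the lemma.

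We first recall the operator behind \eqref{e:trace}. Let $L$ and $L'$ be the central elements of the enveloping algebra which act on $\pi_{j,\nu}$ by $-\nu^2+(k^2-j^2)/4$ and by $j\nu$. On $E_k$ and $E_{k-2}$, the operator $L$ is a connection Laplacian plus a constant, and $L'$ has order one. By the description of the unitary dual, $L\ge0$ on both bundles over any quotient of $\mathbb{H}^3$. Write
\[
\hat\phi(\nu)=h_1(-\nu^2)+k\nu\,h_2(-\nu^2),\qquad H=h_1(L)+L'h_2(L).
\]
Then \eqref{e:trace} is, class by class, the trace formula for $H$ on $E_k$ minus that on $E_{k-2}$. We estimate each bundle separately.

By finite propagation speed, the kernel $H(x,y)$ on $\mathbb{H}^3$ vanishes for $d(x,y)>R$. On any quotient $Y$, the operator $(1+L)H(1+L)$ has norm at most $C\|\phi\|_*$, where $\|\phi\|_*=R^2\|\phi\|_{C^l}$ for a fixed large $l$. Let $n(x)$ be the number of deck transformations that move a lift of $x$ by at most $2$. The Sobolev inequality on unit balls of $\mathbb{H}^3$ gives
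\begin{equation}\label{e:kernel}
|H_Y(x,x)|\le C\,n(x)\|\phi\|_*,\qquad \|H(x,\cdot)\|_{L^2(\mathbb{H}^3)}\le C\|\phi\|_* .
\end{equation}

Let $\Gamma_j$ be the cyclic group of the $j$-th core, $Y_j=\Gamma_j\backslash\mathbb{H}^3$, and $U_j$ the set of points of the $j$-th tube at distance more than $R$ from its boundary. The quantity to be estimated is
\[
\int_{\M_N}\tr\big(H_{\M_N}(x,x)-H(x,x)\big)\,dx-\sum_j\sum_{1\ne\gamma\in\Gamma_j}\int_{Y_j}\tr H(x,\gamma x)\,dx .
\]
The integrands agree on the $U_j$, so we remove these sets from both terms.

The remainder of $\M_N$ is covered by $O(R)$ unit balls, because the concentric tori in a tube shrink towards the core. The integral of $n(x)$ over a unit ball is at most the volume of a ball of radius $3$ in $\mathbb{H}^3$. By \eqref{e:kernel}, the first term is $O(R\|\phi\|_*)$.

For the second term, let $\ell_0$ be the length of the core. At distance $\varrho$ from the axis,
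\[
\cosh d(x,\gamma x)=\cosh\ell_\gamma+\tfrac12D(\gamma)\sinh^2\varrho .
\]
So the volume of $Y_j$ pushes forward to $2\pi\ell_0D(\gamma)^{-1}d(\cosh d)$. The Hilbert--Schmidt norm of $H(x,y)$ depends only on $d(x,y)$. By the Cauchy--Schwarz inequality and \eqref{e:kernel}, the integral attached to $\gamma$ is at most $C\sqrt R\,\|\phi\|_*\,\ell_0/D(\gamma)$.

Only those $\gamma$ which move the boundary of the lifted tube by at most $3R$ contribute outside $U_j$. Let $\delta_\gamma$ be the Euclidean translation length of $\gamma$ on this boundary cylinder, and $\varrho_0$ its radius. Then $D(\gamma)\cosh^2\varrho_0\ge c\,\delta_\gamma^2$. Also $\ell_0\cosh^2\varrho_0\le C$, because the boundary torus has bounded area. Hence $\ell_0/D(\gamma)\le C\delta_\gamma^{-2}$, and $\delta_\gamma\le Ce^{3R/2}$ for the contributing $\gamma$. The $\delta_\gamma$ are the lengths of distinct vectors in a plane lattice whose shortest vector is bounded below. Therefore $\sum\delta_\gamma^{-2}=O(R)$, and \eqref{e:temp} follows.
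\end{proof}

\subsection{Proof of Theorem \ref{t:cusp}}
The manifold $\M_N$ is obtained from $X$ by attaching a 2-cell and a 3-cell for each cusp. We extend the pairing of $X$ by pairing these two cells. The extended pairing differs from a positive one by a sign $s_N$ which is independent of $m$. A subscript $N$ indicates that we use the holonomy of $\M_N$. Since $12\mid N$, the transformation law of $\eta_D$ gives
\begin{equation}\label{e:mod}
\eta_D(\tau_j')^2=(1+N\tau_{j,N})\,\eta_D(\tau_{j,N})^2,\qquad\eta_D(\tau_j'/2)^2=(1+N\tau_{j,N})\,\eta_D(\tau_{j,N}/2)^2 .
\end{equation}
We write $q_j^x=e^{2\pi ix\tau_j'}$, which tends to $1$ for each fixed $x$.

\smallskip
(a) Let $m=2n-2$ and $a=n^2-n+\frac16$. For $v_j$ take the $(n-1)$-th power of the traceless part of the holonomy of $\mu_j$, regarded as an element of $V_2$. It is invariant under $\pi_1(T_j)$ and depends continuously on the representation. So the complex \eqref{e:cone} stays acyclic near the complete structure, and its torsion is continuous.

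The same complex, with $\alpha_j$ in place of $\mu_j$, is a subcomplex of $C_*(\M_N,\rho_m)$. The quotient is the sum of the complexes $V_m/\C v_j\to V_m/\C v_j$ in degrees $3$ and $2$, with differential $\rho_m(\lambda_j)-1$ up to sign and a unimodular factor. These spaces have even dimension. Hence
\[
\T(\M_N,\rho_m)=s_N\,\T_N(X,\rho_m;\alpha)\prod_j\prod_{0<|k|<n}(1-q_j^k).
\]
Each core gives two primitive conjugacy classes. Therefore
\begin{equation}\label{e:fill}
\T(\M_N,\rho_m)F_n(\M_N)=s_N\,\T_N(X,\rho_m;\alpha)\,\Phi^\circ_{m,N}\prod_j(-1)^{n-1}q_j^{-a/2}\eta_D(\tau_j')^2 .
\end{equation}

In homology, write $v_j\otimes\lambda_j=\sum_l\Lambda_{jl}\,v_l\otimes\mu_l$. The matrix $\Lambda$ is continuous in the representation. At the complete structure there is a vector $v'_j$ with $(\mu_j-1)v_j'=v_j$ and $(\lambda_j-1)v_j'=\tau_jv_j$. The boundary of $v_j'\otimes T_j$ then shows that $\Lambda=\mathrm{diag}(\tau_j)$. Since
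\[
\T_N(X,\rho_m;\alpha)=\frac{\T_N(X,\rho_m;\mu)}{\det(1+N\Lambda_N)},
\]
we get
\[
\T_N(X,\rho_m;\alpha)\prod_j(1+N\tau_{j,N})\longrightarrow\T(\M,\rho_m;\mu).
\]

Choose $k_N\in\Z$ with $i^{k_N}=s_N\,i^{\,1+b_1(\M_N)}$, and put $\V_N=\V(\M_N)+3\pi^2ik_N$. By \eqref{e:even}, the left hand side of \eqref{e:fill} is $s_Ne^{-a\V_N/\pi}$ for every $n\ge2$. Pass to a subsequence along which $\V_N$ converges modulo $12\pi^2i$. Its limit $\V$ represents the complex volume and does not depend on $n$. Letting $N\to\infty$ in \eqref{e:fill}, and using \eqref{e:mod} and Lemma \ref{l:unif}, we obtain (a).

\smallskip
(b) Let $m=2n-1$ and $a=n^2-\frac1{12}$. Now $C_*(X,\rho_m)$ is acyclic near the complete structure, and the rank is even. The quotient complex contributes
\[
\prod_j\prod_{k=0}^{n-1}(1-q_j^{k+1/2})(1-q_j^{-k-1/2}).
\]
Hence
\[
\T(\M_N,\rho_m)G_n(\M_N)=\T_N(X,\rho_m)\,\Phi^\circ_{m,N}\prod_j(-1)^nq_j^{-a/2}\frac{\eta_D(\tau_j'/2)^2}{\eta_D(\tau_j')^2}.
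\]
By \eqref{e:odd}, the left hand side is $e^{-a\V_N'/\pi}$, where $\V'_N=\V(\M_N)+3\pi^2i\,\mathrm{Rok}(\M_N)$. Pass to a subsequence along which $\V_N'$ converges modulo $24\pi^2i$, with limit $\V'$. Then \eqref{e:mod} and Lemma \ref{l:unif} give (b). \qed

\subsection{Proof of Corollary \ref{c:limit}}
In all four formulae, the coefficient of the complex volume is $(3r^2-1)/(12\pi)$. Its second difference with step $2$ is $2/\pi$. The signs and the cusp factors cancel, so
\[
\frac{\T_m^2}{\T_{m-2}\T_{m+2}}=\exp\Big(\frac2\pi\V\Big)\frac{\Phi_{m-2}\Phi_{m+2}}{\Phi_m^2}.
\]
Since $\Phi_{m-2}=1+O(e^{-m\ell_{\min}/2})$, the first statement follows.

For a knot, Wada's invariant $\Delta_m(t)$, computed from a fixed presentation, equals $\T(X,\rho_m\otimes t)^{-1}$ up to a factor $(\pm t^l)^{r}$ whose sign and exponent $l$ are independent of $m$ \cite{Ki}. For odd $m$ this gives $\Delta_m(1)=\T_m^{-1}$.

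For even $m$ we use the argument of \cite{Ya,Go}, keeping track of the sign. Take $\mu_1$ to be the null-homologous longitude. In $C_*(X,\rho_m\otimes t)$ we have $\partial(v_1\otimes T_1)=\pm(t-1)\,v_1\otimes\mu_1$. These two chains span a subcomplex whose quotient is acyclic at $t=1$. Both $\lim_{t\to1}(t-1)\T(X,\rho_m\otimes t)$ and $\T(\M,\rho_m;\mu)$ equal the torsion of this quotient at $t=1$, up to signs independent of $m$. So
\[
\lim_{t\to1}\frac{\Delta_m(t)}{t-1}=\pm\T_m^{-1}
\]
with a sign independent of $m$. The sign and the factors $t-1$ cancel in $\Delta_{m-2}\Delta_{m+2}/\Delta_m^2$. Applying $\frac\pi2\log$ gives convergence to the complex volume in $\C/i\pi^2\Z$ for each parity, which is the conjecture of \cite{A}. \qed

\end{document}
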